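\documentclass[11pt, a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{esint}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\L}{\operatorname{L}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\W}{\operatorname{W}}
\newcommand{\Wt}{\widetilde{\operatorname{W}}{}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\Sa}{\mathsf{S}}
\newcommand{\Da}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\semi}[1]{[\,#1\,]}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Inverting the fractional $p$-Laplacian]{Non-local self-improving properties:\\ Inverting the fractional $p$-Laplacian}
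\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For linear non-local equations with measurable kernels, invertibility is known to spread from the energy space to all nearby fractional Sobolev spaces. The corresponding question for the fractional $p$-Laplacian of order $s$ is answered for $p>2$ and $sp \neq 2$. If $sp<2$, the operator is a homeomorphism on every nearby space, so very weak solutions exist, are unique and depend continuously on the data. If $sp>2$, uniqueness fails arbitrarily close to the energy space. The same construction shows that very weak solutions to the classical $p$-Laplace equation are not unique in $\W^{1,q}_0$ when $p \neq 2$ and $q<p$. This answers a question going back to Iwaniec and Sbordone.
\end{abstract}

\maketitle

\section{Introduction}

Much of the recent regularity theory for non-local problems concerns equations $\Lop u = f$ in a bounded open set $\Omega \subset \R^n$, where $u$ vanishes outside $\Omega$ and
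\begin{align}
\label{eq:operator}
 \langle \Lop u, \phi \rangle := \iint_{\R^n \times \R^n} A(x,y) \frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))(\phi(x)-\phi(y))}{|x-y|^{n+sp}} \, \d x \, \d y.
\end{align}
Here $0<s<1<p<\infty$, and the kernel $A$ is merely measurable with
\begin{align}
\label{eq:ellip}
 0< \lambda \leq A(x,y) \leq \lambda^{-1} \qquad (\text{a.e. } (x,y) \in \R^n \times \R^n).
\end{align}
By monotonicity, $\Lop$ is invertible on the energy space $\W^{s,p}$. For $p=2$, Bass--Ren \cite{BR} and Kuusi--Mingione--Sire \cite{KMS} discovered that solutions are automatically more regular than their energy suggests. Auscher, Bortz, Egert and Saari \cite{ABES} traced this back to a single fact. By \v{S}ne\u{\i}berg's lemma \cite{Sneiberg}, invertibility persists on all spaces $\W^{\sigma,q}$ with $(\sigma,q)$ near $(s,2)$. See \cite{MS} for the Dirichlet problem in Lipschitz domains. This fact says more than regularity. Below the energy space, where $u$ is no longer a test function, it asserts that \emph{very weak} solutions exist, are unique and depend continuously on $f$.

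For $p \neq 2$ there is no linear operator to interpolate. Estimates for a single solution survive, as Schikorra \cite{Schikorra} showed by means of non-linear commutators, see also \cite{LS}. But they give no control on the difference of two solutions. This obstacle is well known from the second-order theory. By the work of Iwaniec--Sbordone \cite{IS} and Lewis \cite{Lewis}, the equation $\Delta_p u = f$ has a theory of a priori estimates and existence in $\W^{1,q}_0$ for $q$ slightly below $p$, see also \cite{BS}. Whether these solutions are unique was left open in \cite{IS,GIS} and, to our knowledge, has remained open. Uniqueness is known in certain grand Sobolev spaces, which are smaller than every $\W^{1,q}_0$ with $q<p$ \cite{GIS}. At the other end of the scale, it fails for $q$ close to $\max(1,p-1)$ by the examples of Colombo--Tione \cite{CT}.

We address both the non-local and the local question, and the answers differ. Suppose first that $p>2$ and $sp<2$, and that $\Omega$ is, for instance, a Lipschitz domain. In Section~\ref{sec:very weak} we prove that $\Lop$ is a \emph{homeomorphism} from the functions in $\W^{\sigma,q}$ that vanish outside $\Omega$ onto the corresponding dual space, for all $(\sigma,q)$ near $(s,p)$, and that
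\begin{align*}
 \semi{u-v}_{\sigma,q}^{p+1} \lesssim \|\Lop u - \Lop v\| \, \big(\semi{u}_{\sigma,q} + \semi{v}_{\sigma,q}\big)^2.
\end{align*}
No regularity of $A$ is needed. This is Theorem~\ref{thm:main}, the non-linear counterpart of the invertibility result in \cite{ABES}.

Let us describe the proof. The difference $w=u-v$ solves a linear equation whose kernel is comparable to $\varrho(x,y)|x-y|^{-n-sp}$, where
\begin{align*}
 \varrho(x,y) = \big(|u(x)-u(y)| + |v(x)-v(y)|\big)^{p-2}.
\end{align*}
This weight is neither bounded above nor below. However, a power of it satisfies the \emph{triangle inequality}, a property that the local weight $(|\nabla u| + |\nabla v|)^{p-2}$ has no way of sharing. In Section~\ref{sec:form} we show that this alone yields a commutator estimate, uniformly in $u$ and $v$. To this end, the powers of $|x-y|$ that are moved from one function to the other in \cite{ABES} are replaced with powers of the total jump rate of the linearized kernel.

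The restriction $sp<2$ is not technical. In Section~\ref{sec:nonunique} we show that for $p>2$ and $sp>2$ there are two distinct solutions with the same data that lie in $\W^{\sigma,p}$ for every $\sigma<s$ (Theorem~\ref{thm:nonlocal counter}). Finally, in Section~\ref{sec:local} we settle the problem of Iwaniec and Sbordone in the negative. For every $p \neq 2$ there are $u \neq v$ in $\bigcap_{q<p} \W^{1,q}_0(\Omega)$ with $\Delta_p u = \Delta_p v$ (Theorem~\ref{thm:local counter}). Thus, like the gain in differentiability, invertibility of the degenerate operator near the energy space is an effect of non-locality. We make no claim in the borderline case $sp=2$, or for $p<2$ when $s<1$.

\section{Notation}
\label{sec:notation}

All functions are real valued, $n \geq 2$, and $\Omega \subset \R^n$ is open, bounded and non-empty. We write $\delta u(x,y) := u(x)-u(y)$ and, for $\sigma \in (0,1)$ and $q \in [1,\infty)$,
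\begin{align*}
 \semi{u}_{\sigma,q} := \bigg(\iint_{\R^n \times \R^n} \frac{|\delta u|^q}{|x-y|^{n+\sigma q}} \, \d x \, \d y \bigg)^{1/q}.
\end{align*}
The space $\Wt^{\sigma,q}$ consists of all $u \in \W^{\sigma,q}(\R^n)$ that vanish almost everywhere outside $\Omega$. It is a Banach space for the norm $\semi{\cdot}_{\sigma,q}$ and it is reflexive if $q>1$. By the inequalities of H\"older and Sobolev,
\begin{align}
\label{eq:embedding}
 \Wt^{\sigma_0,q_0} \subset \Wt^{\sigma_1,q_1} \qquad (\sigma_1<\sigma_0, \ \sigma_1 - n/q_1 < \sigma_0 - n/q_0).
\end{align}
To $(\sigma,q)$ near $(s,p)$ we associate the exponents $(\hat\sigma, \hat q)$ given by
\begin{align*}
 (p-1)\sigma + \hat\sigma = sp, \qquad \frac{p-1}{q} + \frac{1}{\hat q} = 1.
\end{align*}
For $p \geq 2$ and $\xi,\xi' \in \R$ we have
\begin{align}
\label{eq:monotone}
 |\xi|^{p-2}\xi - |\xi'|^{p-2}\xi' = c(\xi,\xi') \, (|\xi|+|\xi'|)^{p-2} (\xi-\xi') \quad \text{with } c(\xi,\xi') \approx 1.
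\end{align}
Hence H\"older's inequality shows that \eqref{eq:operator} defines a continuous map $\Lop: \Wt^{\sigma,q} \to (\Wt^{\hat\sigma,\hat q})^*$.

Until the end of Section~\ref{sec:very weak} we assume the \emph{exterior density condition}
\begin{align}
\label{eq:density}
 |B(x,r) \setminus \Omega| \geq c_0 |B(x,r)| \qquad (x \notin \Omega, \ r>0),
\end{align}
which holds for instance in Lipschitz domains. For $j \in \Z$ let
\begin{align*}
 B_j(x) := B(x,2^{2-j}), \qquad Z_j := \{(x,y) : 2^{-j-1} < |x-y| \leq 2^{-j}\}.
\end{align*}
The single and double averages of a function $F$ on $\R^n \times \R^n$ are
\begin{align*}
 \Sa_j F(x) := \fint_{B_j(x)} F(x,y) \, \d y, \qquad \Da_j F(x) := \fint_{B_j(x)} \fint_{B_j(x)} F(y,z) \, \d y \, \d z.
\end{align*}

We shall use a dyadic decomposition adapted to $\Omega$. Let $\eta_j$ be a standard mollifier supported in $B(0,2^{-j})$. Let $\zeta_j$ be smooth with $0 \leq \zeta_j \leq 1$ and $|\nabla \zeta_j| \lesssim 2^j$, equal to $1$ where $\dist(\cdot,{}^c\Omega) \geq 2^{-j}$ and equal to $0$ where $\dist(\cdot,{}^c\Omega) \leq 2^{-j-1}$. For $w \in \L^1(\R^n)$ vanishing outside $\Omega$ put
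\begin{align*}
 P_j w := \zeta_j (\eta_j \ast w), \qquad w_j := P_j w - P_{j-1} w.
\end{align*}
These functions belong to $\C_0^\infty(\Omega)$ and vanish if $j$ is sufficiently negative. For $|x'-x| \leq 2^{-j}$ they satisfy
\begin{align}
\label{eq:P1}
 |w(x) - P_j w(x)| &\lesssim \Sa_j|\delta w|(x), \\
\label{eq:P2}
 |w_j(x')| + 2^{-j}|\nabla w_j(x')| + 2^{-j}|\nabla P_j w(x')| &\lesssim \Da_j|\delta w|(x) \leq 2 \, \Sa_j|\delta w|(x).
\end{align}
Indeed, if $\dist(x',{}^c\Omega)>2^{1-j}$, with $x'=x$ in the case of \eqref{eq:P1}, then the cut-offs equal $1$ near $x'$ and these are the usual bounds for mollifiers. Otherwise $w$ vanishes on a fixed portion of $B_j(x)$ by \eqref{eq:density}. Then $|w(x)| \lesssim \Sa_j|\delta w|(x)$ and $\fint_{B_j(x)}|w| \lesssim \Da_j|\delta w|(x)$, and each term can be estimated on its own.

Next, let $\phi_j \in \C_0^1(\Omega)$ vanish for all sufficiently negative $j$. From
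\begin{align*}
 \|\phi_j(\cdot+h) - \phi_j\|_q \leq \min(2\|\phi_j\|_q, |h| \|\nabla \phi_j\|_q)
\end{align*}
and Young's convolution inequality on $\Z$ we obtain
\begin{align}
\label{eq:synthesis}
 \Big[\sum_j \phi_j \Big]_{\sigma,q}^q \lesssim \sum_j 2^{j\sigma q} \big(\|\phi_j\|_q + 2^{-j}\|\nabla \phi_j\|_q\big)^q.
\end{align}
By Jensen's inequality, $\sum_j 2^{j \sigma q}\|\Sa_j|\delta w|\|_q^q \lesssim \semi{w}_{\sigma,q}^q$. Therefore $w = \sum_j w_j$ in $\Wt^{\sigma,q}$ for every $w$ in that space. In particular, $\C_0^\infty(\Omega)$ is dense.

\section{Analysis of the linearized Dirichlet form}
\label{sec:form}

In this section and the next we assume
\begin{align*}
 p>2, \qquad \tau := sp < 2.
\end{align*}
We fix $u,v \in \L^{p-1}(\R^n)$ that vanish outside $\Omega$ and are not both zero, and put
\begin{align*}
 \varrho := (|\delta u| + |\delta v|)^{p-2}, \qquad \gamma := \min\big(1, \tfrac{1}{p-2}\big).
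\end{align*}
Then $\varrho^\gamma$ is symmetric and satisfies the triangle inequality. Implicit constants in this section depend only on $n,s,p,c_0$, and never on $u$ and $v$. The following observation lets us decouple the weight from the differences.

\begin{lem}
\label{lem:three point}
Let $w$ be any function and $e := \varrho |\delta w|^2$. Then
\begin{align*}
 \varrho(x,y) |\delta w(x,z)|^2 \lesssim e(x,y) + e(x,z) + e(y,z) \qquad (x,y,z \in \R^n).
\end{align*}
\end{lem}

\begin{proof}
If $\varrho(x,y) \leq 2^{1/\gamma}\varrho(x,z)$, then the left-hand side is at most $2^{1/\gamma}e(x,z)$. If not, then $\varrho(x,y) \leq 2^{1/\gamma}\varrho(y,z)$ by the triangle inequality, and we use $|\delta w(x,z)|^2 \leq 2|\delta w(x,y)|^2 + 2|\delta w(y,z)|^2$.
\end{proof}

Fix a smooth $\chi$ with $\mathbf{1}_{B(0,4)} \leq \chi \leq \mathbf{1}_{B(0,8)}$ and define
\begin{align*}
 m_j &:= \Sa_j \varrho, \\
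 \mu_j(x) &:= 2^{2jn} \iint \chi(2^j(x-y)) \chi(2^j(x-z)) \varrho(y,z) \, \d y \, \d z, \\
 \Lambda_j &:= \sum_{i \leq j} 2^{i\tau} \mu_i.
\end{align*}
One may think of $\Lambda_j(x)$ as the rate of jumps longer than $2^{-j}$ near $x$. Since $\mu_i \lesssim 2^{in}\int (|u|+|v|)^{p-2}$ and $\mu_i(x)>0$ for $i$ sufficiently negative, $\Lambda_j$ is finite and positive. Comparing balls, and using $\varrho(y,z) \lesssim \varrho(x,y) + \varrho(x,z)$ in the last step, we get
\begin{align}
\label{eq:mu}
 \Da_j \varrho \lesssim \mu_j, \qquad \mu_j + 2^{-j}|\nabla \mu_j| \lesssim \Da_{j-1}\varrho \lesssim \min(\mu_{j-1}, m_{j-1}).
\end{align}
Consequently $\Lambda_j$ is of class $\C^1$, and for some constant $C_0 \geq 1$,
\begin{align}
\label{eq:Lambda}
 \Lambda_j \leq \Lambda_{j+1} \leq 2^{C_0} \Lambda_j, \qquad |\nabla \Lambda_j| \lesssim 2^j \Lambda_j.
\end{align}
The functions $m_j$ are rough, but they are controlled as follows.

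\begin{lem}
\label{lem:rate}
Let $\vartheta := \tau/(4C_0)$. Then for every $l \in \Z$,
\begin{align*}
 \sum_{i \leq l} 2^{i\tau} m_i \Big(\frac{\Lambda_l}{\Lambda_i}\Big)^{\vartheta} \lesssim 2^{l\tau} m_l + \Lambda_l.
\end{align*}
\end{lem}

\begin{proof}
Take the $\L^{1/\gamma}$-average of $\varrho(x,y)^\gamma \leq \varrho(x,z)^\gamma + \varrho(z,y)^\gamma$ over $y \in B_k(x)$ and $z \in B_{k+1}(x)$. Minkowski's inequality and \eqref{eq:mu} give $m_k^\gamma \leq m_{k+1}^\gamma + C\mu_k^\gamma$. Summing over $i \leq k<l$ and using H\"older's inequality, we obtain
\begin{align*}
 m_i \lesssim m_l + \sum_{i \leq k < l} 2^{(k-i)\tau/2} \mu_k.
\end{align*}
Since $(\Lambda_k/\Lambda_i)^\vartheta \leq 2^{(k-i)\tau/4}$ for $i \leq k$, the sums in $i$ are geometric. The left-hand side of the claim is therefore controlled by
\begin{align*}
 2^{l\tau}m_l + \Lambda_l^\vartheta \sum_{k<l} (\Lambda_k - \Lambda_{k-1}) \Lambda_k^{-\vartheta}
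 \leq 2^{l\tau}m_l + \Lambda_l^\vartheta \int_0^{\Lambda_l} t^{-\vartheta} \, \d t,
\end{align*}
and we have $\vartheta \leq 1/2$.
\end{proof}

\begin{defn}
\label{def:weight}
Let $0<\kappa \leq 1$. A sequence $(\omega_j)_{j \in \Z}$ of positive $\C^1$-functions on $\R^n$ is a \emph{$\kappa$-weight} if
\begin{align*}
 |\nabla \log \omega_j| \leq \kappa 2^j, \qquad \Big|\log \frac{\omega_{j+1}}{\omega_j}\Big| \leq \kappa \log \frac{\Lambda_{j+1}}{\Lambda_j} \qquad (j \in \Z).
\end{align*}
In this case we put $\omega(x,y) := \omega_i(x)$ for $(x,y) \in Z_i$.
\end{defn}

The second condition says that the weight may change from one scale to the next only as much as the jump rate does. This is needed because $\Lambda_j$ can stay almost constant over arbitrarily many scales. The definition and \eqref{eq:Lambda} give
\begin{align}
\label{eq:slow}
 \omega_j(x) \approx \omega_j(y) \quad (|x-y| \leq 2^{3-j}), \qquad \omega_j \leq 2^{C_0 \kappa |i-j|} \omega_i.
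\end{align}
If $C_0 \kappa \leq 1$, it follows for every measurable $F \geq 0$ that
\begin{align}
\label{eq:Fubini}
 \sum_j 2^{j\tau} \int \omega_j \, \Sa_j F \, \d x \lesssim \iint \frac{\omega F}{|x-y|^{n+\tau}} \, \d x \, \d y \approx \sum_j 2^{j\tau} \int \omega_j \, \Da_j F \, \d x.
\end{align}
Indeed, by Tonelli's theorem a pair $(x,y) \in Z_i$ enters the $j$-th term of either sum only for $j \leq i+3$, and then with density $\lesssim 2^{j(n+\tau)}\omega_j(x)$. These densities sum to at most $C2^{i(n+\tau)}\omega_i(x)$. For $j=i$ the density in the last sum is comparable to that quantity.

We come to the key estimate. It provides a function whose differences are almost $\omega \, \delta w$.

\begin{prop}
\label{prop:commutator}
There exists $\kappa_0 \in (0,1/C_0]$, depending only on $n,s,p,c_0$, with the following property. Let $(\omega_j)$ be a $\kappa$-weight with $\kappa \leq \kappa_0$ and let $w \in \Wt^{s/2,1}$. Then $\phi := \sum_j \omega_j w_j$ converges absolutely almost everywhere and
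\begin{align*}
 \iint \frac{\varrho \, |\delta \phi - \omega \, \delta w|^2}{\omega \, |x-y|^{n+\tau}} \, \d x \, \d y \lesssim \kappa^2 E, \qquad \text{where } E := \iint \frac{\omega \varrho \, |\delta w|^2}{|x-y|^{n+\tau}} \, \d x \, \d y.
\end{align*}
\end{prop}

\begin{proof}
We have $\|w-P_jw\|_1 \lesssim 2^{-js/2}\semi{w}_{s/2,1}$ by \eqref{eq:P1}. In view of \eqref{eq:slow}, the series $\sum_{j \geq 0} (1+\omega_j)|w-P_jw|$ converges almost everywhere once $C_0\kappa_0<s/2$. This justifies all manipulations of series below.

Put $\Theta_j := \Sa_j|\delta w|^2$ and $T_j := 2^{j\tau}m_j\Theta_j$. Averaging Lemma~\ref{lem:three point} over $y,z \in B_j(x)$ gives $m_j\Theta_j \lesssim \Sa_j e + \Da_j e$, and so by \eqref{eq:Fubini},
\begin{align}
\label{eq:T}
 \sum_j \int \omega_j T_j \, \d x \lesssim E.
\end{align}
Let $\|\cdot\|_{(i)}$ be the $\L^2$-norm on $Z_i$ for the measure $\varrho \, \omega^{-1}|x-y|^{-n-\tau} \, \d x \, \d y$. On $Z_i$ we write $\delta\phi - \omega \, \delta w = \sum_j R_j$, where $R_j := \delta(\omega_j w_j) - \omega_i(x) \delta w_j$.

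\emph{Low frequencies.} For $j \leq i$ we use
\begin{align*}
 R_j = (\omega_j(x) - \omega_i(x)) \, \delta w_j(x,y) + (\omega_j(x) - \omega_j(y)) \, w_j(y).
\end{align*}
By Definition~\ref{def:weight}, \eqref{eq:slow} and \eqref{eq:P2}, the latter applied with center $x$ and with center $y$,
\begin{align*}
 |R_j|^2 \lesssim \kappa^2 (1+i-j)^2 \, 2^{(C_0\kappa-2)(i-j)} \, \omega_i(x)\omega_j(x) \min(\Theta_j(x), \Theta_j(y)).
\end{align*}
Averaging $\varrho(x,y) \lesssim \varrho(x,z) + \varrho(y,z)$ over $z \in B(x,2^{-j})$ yields $\varrho(x,y) \lesssim m_j(x) + m_j(y)$. For fixed $x$ or $y$, the integral of $|x-y|^{-n-\tau}$ over $Z_i$ is comparable to $2^{i\tau}$. Hence
\begin{align*}
 \|R_j\|_{(i)}^2 \lesssim \kappa^2 (1+i-j)^2 \, 2^{(C_0\kappa + \tau - 2)(i-j)} \int \omega_j T_j \, \d x.
\end{align*}
\emph{Here we use $\tau<2$.} If $C_0\kappa_0 \leq (2-\tau)/2$, then Young's convolution inequality and \eqref{eq:T} give $\sum_i \|\sum_{j \leq i} R_j\|_{(i)}^2 \lesssim \kappa^2 E$.

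\emph{High frequencies.} Summation by parts leads to
\begin{align*}
 \sum_{j>i} R_j = h_i(x) - h_i(y) + (\omega_i(x) - \omega_i(y))(w-P_iw)(y),
\end{align*}
where
\begin{align*}
 h_i := \sum_{j>i} (\omega_j - \omega_i) w_j = \sum_{l \geq i} (\omega_{l+1} - \omega_l)(w - P_l w).
\end{align*}
Using \eqref{eq:P1}, we find
\begin{align}
\label{eq:high}
 \Big\|\sum_{j>i} R_j\Big\|_{(i)}^2 \lesssim \int 2^{i\tau} m_i \omega_i^{-1} |h_i|^2 \, \d x + \kappa^2 \int \omega_i T_i \, \d x.
\end{align}
We estimate the first integrand pointwise. Let $\beta_l := (\Lambda_{l+1} - \Lambda_l)/\Lambda_l$. By \eqref{eq:Lambda} and \eqref{eq:mu},
\begin{align}
\label{eq:beta}
 \beta_l \lesssim 1, \qquad \beta_l \Lambda_l \lesssim 2^{l\tau} m_l,
\end{align}
and by definition of a $\kappa$-weight, $|\omega_{l+1} - \omega_l| \lesssim \kappa \beta_l \omega_l$. Thus, with $\vartheta$ as in Lemma~\ref{lem:rate},
\begin{align*}
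 |h_i|^2 \lesssim \kappa^2 \bigg(\sum_{l \geq i} \beta_l \omega_l \Lambda_l^{-\vartheta}\bigg) \bigg(\sum_{l \geq i} \beta_l \omega_l \Lambda_l^{\vartheta} \Theta_l\bigg).
\end{align*}
We have $\omega_l \leq \omega_i (\Lambda_l/\Lambda_i)^\kappa$ for $l \geq i$. So, if $\kappa_0 \leq \vartheta/2$, the first bracket is controlled by
\begin{align*}
 \omega_i \Lambda_i^{-\kappa} \int_{\Lambda_i}^\infty t^{\kappa - \vartheta - 1} \, \d t \lesssim \omega_i \Lambda_i^{-\vartheta}.
\end{align*}
Interchanging the sums and applying Lemma~\ref{lem:rate} and \eqref{eq:beta}, we arrive at
\begin{align*}
 \sum_i 2^{i\tau} m_i \omega_i^{-1} |h_i|^2 \lesssim \kappa^2 \sum_l \beta_l \omega_l \Theta_l \big(2^{l\tau}m_l + \Lambda_l\big) \lesssim \kappa^2 \sum_l \omega_l T_l.
\end{align*}
Together with \eqref{eq:high} and \eqref{eq:T}, this completes the proof.
\end{proof}

\section{Very weak solutions to non-linear non-local problems}
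\label{sec:very weak}

We shall test the equation for $w=u-v$ with the function $\phi$ from Proposition~\ref{prop:commutator}. From now on, implicit constants may also depend on $\lambda$, $\sigma$ and $q$.

\subsection{Choice of the weight}

To reach $\Wt^{\sigma,q}$, one would like to take $\omega = |x-y|^{sp-\sigma q}(|\delta u| + |\delta v|)^{q-p}$. This is not a $\kappa$-weight, but a product of powers of two jump rates turns out to be a good enough substitute.

\begin{lem}
\label{lem:weight}
Given $\kappa \in (0,\kappa_0]$, there exists $\eps>0$, depending only on $\kappa,n,s,p$, such that the following holds for $|\sigma-s|, |q-p|<\eps$. Let $u \neq v$ belong to $\Wt^{\sigma,q}$ and put $w := u-v$ and $M := \semi{u}_{\sigma,q} + \semi{v}_{\sigma,q}$. Then there is a $\kappa$-weight for which $E$ and $\phi$ from Proposition~\ref{prop:commutator} satisfy $\phi \in \Wt^{\hat\sigma,\hat q}$ and
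\begin{align*}
 E \lesssim M^q, \qquad \semi{\phi}_{\hat\sigma,\hat q} \lesssim M^{q-p+1}, \qquad \semi{w}_{\sigma,q}^{p+1} \lesssim E M^{p+1-q}.
\end{align*}
\end{lem}

\begin{proof}
Define $p_1>p$, $\theta \in (0,1)$ and $\nu>s$ by
\begin{align*}
 \frac{1}{p_1} = \frac{1}{p} - \frac{s}{4n}, \qquad \frac{1}{p} = \frac{\theta}{p-2} + \frac{1-\theta}{p_1}, \qquad \nu = \frac{sp}{p-1}.
\end{align*}
We take $\eps$ so small that $s/2<\sigma<\min(\nu,1)$, $0<\hat\sigma<1$, $|q-p|<1$, $sq<2n$ and $|1/q-1/p|<s/(4n)$. With $d := |\delta u| + |\delta v|$ put
\begin{align*}
 O_{j,r} := (\Da_j d^r)^{1/r}, \qquad H_j := \sup_{i \leq j} 2^{(i-j)\nu} O_{i,p_1}, \qquad \xi_j := \frac{O_{j,p-2}}{H_j}.
\end{align*}

\emph{Step 1: A majorant.} Since $0<1/q-1/p_1<s/(2n)$, the Sobolev--Poincar\'e inequality of order $s/2$ on balls, which follows from \cite[Thm.~6.7]{DPV} by scaling, gives
\begin{align*}
 O_{j,p_1}(x)^q \lesssim 2^{j(n-sq/2)} \iint_{B_j(x) \times B_j(x)} \frac{d(y,z)^q}{|y-z|^{n+sq/2}} \, \d y \, \d z.
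\end{align*}
We integrate in $x$, multiply by $2^{j\sigma q}$ and sum over $j$. As $\sigma>s/2$, this yields $\sum_j 2^{j\sigma q}\|O_{j,p_1}\|_q^q \lesssim M^q$. As $\nu>\sigma$, we also get
\begin{align}
\label{eq:H}
 \sum_j 2^{j\sigma q} \|H_j\|_q^q \lesssim M^q.
\end{align}
The functions $H_j$ are finite and positive. By H\"older's inequality,
\begin{align}
\label{eq:interpolation}
 0 \leq \xi_j \leq 1, \qquad O_{j,p} \leq \xi_j^\theta H_j.
\end{align}

\emph{Step 2: The weight.} Let $t := s(p-1)$ and $\tilde\Lambda_j := \sum_{i \leq j} 2^{it}\mu_i$. As before, $|\nabla \tilde\Lambda_j| \lesssim 2^j \tilde\Lambda_j$. Since $t<\tau$, we have $\Lambda_j \leq 2^{(j+1)(\tau-t)}\tilde\Lambda_j$, whence
\begin{align*}
 1 \leq \frac{\tilde\Lambda_{j+1}}{\tilde\Lambda_j} = 1 + \frac{2^{(j+1)t}\mu_{j+1}}{\tilde\Lambda_j} \leq 1 + \frac{2^{(j+1)\tau}\mu_{j+1}}{\Lambda_j} = \frac{\Lambda_{j+1}}{\Lambda_j}.
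\end{align*}
We define $\omega_j := \Lambda_j^a \tilde\Lambda_j^b$, where $a$ and $b$ solve
\begin{align*}
 a\tau + bt = \sigma q - sp, \qquad (a+b)(p-2) = q-p.
\end{align*}
Both tend to $0$ with $\eps$. So, for small $\eps$, this is a $\kappa$-weight and $(p-2)(|a|+|b|) \leq \theta$. From \eqref{eq:mu} and $\nu(p-2)<t<\tau$ we infer
\begin{align*}
 (\xi_j H_j)^{p-2} \lesssim 2^{-j\tau}\Lambda_j \leq 2^{-jt}\tilde\Lambda_j \lesssim H_j^{p-2},
\end{align*}
and therefore
\begin{align}
\label{eq:omega}
 \xi_j^\theta \lesssim \frac{\omega_j}{2^{j(\sigma q-sp)}H_j^{q-p}} \lesssim \xi_j^{-\theta}.
\end{align}

\emph{Step 3: The estimates.} By \eqref{eq:interpolation} and \eqref{eq:omega},
\begin{align}
\label{eq:upper}
 \omega_j O_{j,p} \lesssim 2^{j(\sigma q-sp)} H_j^{q-p+1}.
\end{align}
Since $\varrho|\delta w|^2 \leq d^p$ and $O_{j,p} \leq H_j$, we obtain $E \lesssim M^q$ from \eqref{eq:Fubini} and \eqref{eq:H}.

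Next, \eqref{eq:P2} and \eqref{eq:upper} show that $\phi_j := \omega_j w_j$ satisfies
\begin{align*}
 2^{j\hat\sigma}\big(|\phi_j| + 2^{-j}|\nabla \phi_j|\big) \lesssim (2^{j\sigma}H_j)^{q-p+1}.
\end{align*}
As $\hat q(q-p+1)=q$, the bound for $\phi$ follows from \eqref{eq:synthesis} and \eqref{eq:H}.

Finally, let $o_j := (\Da_j|\delta w|^p)^{1/p}$. Then $o_j \leq O_{j,p}$, so $\xi_j^\theta \geq o_j/H_j$. Since $\varrho|\delta w|^2 \geq |\delta w|^p$, the lower bound in \eqref{eq:omega} and \eqref{eq:Fubini} imply
\begin{align*}
 E \gtrsim \sum_j 2^{j\sigma q} \int H_j^q \Big(\frac{o_j}{H_j}\Big)^{p+1} \, \d x.
\end{align*}
By \eqref{eq:P2}, \eqref{eq:synthesis}, H\"older's inequality and \eqref{eq:H},
\begin{align*}
 \semi{w}_{\sigma,q}^q \lesssim \sum_j 2^{j\sigma q} \int H_j^q \Big(\frac{o_j}{H_j}\Big)^{q} \, \d x \lesssim E^{\frac{q}{p+1}} (M^q)^{1-\frac{q}{p+1}},
\end{align*}
which is the last claim.
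\end{proof}

\subsection{Proof of a global invertibility result}

For surjectivity we need a dense set of data with regular solutions. Interior results of this kind are known \cite{KMS,Schikorra}. We include a short proof up to the boundary, which is Widman's hole filling \cite{Widman} applied to scales instead of annuli.

\begin{lem}
\label{lem:regular}
There exists $s_1 \in (s,1)$, depending only on $n,s,p,\lambda,c_0$, such that for every $f \in \L^\infty(\Omega)$ the equation $\Lop u = f$ has a solution $u \in \Wt^{s_1,p}$.
\end{lem}

\begin{proof}
Minimizing the energy gives a solution $u \in \Wt^{s,p}$. Let $\iota := \min(s,1-s)$ and
\begin{align*}
 a_i := \iint_{Z_i} \frac{|\delta u|^p}{|x-y|^{n+sp}} \, \d x \, \d y, \qquad I_j := \sum_i 2^{-\iota|i-j|}a_i.
\end{align*}
By \eqref{eq:P1} and \eqref{eq:P2} we have $\|u-P_ju\|_p + 2^{-j}\|\nabla P_ju\|_p \lesssim 2^{-js}I_j^{1/p}$. We test the equation with $u-P_ju$ for $j \geq 0$. On $Z_i$ with $i \geq j$ we estimate $\delta P_j u$ through $\nabla P_ju$. On $Z_i$ with $i<j$ we use the bound for $u-P_ju$. With $1/p+1/p'=1$, this gives
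\begin{align*}
 \sum_{i \geq j} a_i \lesssim \Big(2^{-js}\|f\|_{p'} + \sum_i 2^{-\iota|i-j|}a_i^{1/p'}\Big) I_j^{1/p} \lesssim 2^{-js}\|f\|_{p'}^{p'} + I_j.
\end{align*}
Multiply by $2^{\eta j}$, where $0<\eta \leq \iota/2$, and sum over $0 \leq j \leq N$. We obtain
\begin{align*}
 \frac{1}{\eta}\sum_{i \geq 0} \big(2^{\eta \min(i,N)} - 1\big) a_i \leq C \|f\|_{p'}^{p'} + C\sum_i 2^{\eta\min(i,N)}a_i
\end{align*}
with $C$ independent of $\eta$ and $N$. All sums are finite. For $\eta \leq 1/(2C)$ we can absorb the terms with $i \geq 0$ and let $N \to \infty$. Thus $\sum_i 2^{\eta i}a_i<\infty$, which is the claim with $s_1 = s+\eta/p$.
\end{proof}

\begin{thm}
\label{thm:main}
Let $p>2$ and $sp<2$, and assume \eqref{eq:ellip} and \eqref{eq:density}. There exists $\eps>0$, depending only on $n,s,p,\lambda,c_0$, such that for $|\sigma-s|, |q-p|<\eps$ the map
\begin{align*}
 \Lop : \Wt^{\sigma,q} \to (\Wt^{\hat\sigma,\hat q})^*
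\end{align*}
is a homeomorphism. For all $u,v \in \Wt^{\sigma,q}$ we have
\begin{align}
\label{eq:stability}
 \semi{u-v}_{\sigma,q}^{p+1} \lesssim \|\Lop u - \Lop v\|_{(\Wt^{\hat\sigma,\hat q})^*} \big(\semi{u}_{\sigma,q} + \semi{v}_{\sigma,q}\big)^2.
\end{align}
The inverses for different pairs $(\sigma,q)$ agree on their common domain of definition.
\end{thm}

\begin{proof}
Let $u \neq v$. We take $w$, $M$, $\omega$, $E$ and $\phi$ from Lemma~\ref{lem:weight}, for a value of $\kappa$ still to be chosen. In particular, $E$ is finite and $\phi$ is an admissible test function. By \eqref{eq:monotone} there is a measurable $\tilde A$, with positive upper and lower bounds depending only on $\lambda$ and $p$, such that
\begin{align*}
 \langle \Lop u - \Lop v, \phi \rangle = \iint \frac{\tilde A \varrho \, \delta w \, \big(\omega \, \delta w + (\delta\phi - \omega \, \delta w)\big)}{|x-y|^{n+\tau}} \, \d x \, \d y.
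\end{align*}
The Cauchy--Schwarz inequality and Proposition~\ref{prop:commutator} bound this from below by $(c-C\kappa)E$, where $c,C>0$ depend only on $n,s,p,\lambda,c_0$. We fix $\kappa \leq \min(\kappa_0, c/(2C))$, which in turn fixes $\eps$. Then
\begin{align*}
 \semi{w}_{\sigma,q}^{p+1} \lesssim E M^{p+1-q} \lesssim \|\Lop u - \Lop v\| \, \semi{\phi}_{\hat\sigma,\hat q} \, M^{p+1-q} \lesssim \|\Lop u - \Lop v\| \, M^2.
\end{align*}
This proves \eqref{eq:stability}.

Taking $v=0$ gives $\semi{u}_{\sigma,q}^{p-1} \lesssim \|\Lop u\|$. Together with \eqref{eq:stability}, this shows that $\Lop$ is injective, has closed range, and has a continuous inverse on its range. After decreasing $\eps$ we have $\Wt^{s_1,p} \subset \Wt^{\sigma,q}$ by \eqref{eq:embedding}. So the range contains $\L^\infty(\Omega)$ by Lemma~\ref{lem:regular}. This subspace is dense in $(\Wt^{\hat\sigma,\hat q})^*$ by reflexivity, and hence $\Lop$ is onto.

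Lastly, any two of the spaces under consideration embed into a third one by \eqref{eq:embedding}. Consistency of the inverses follows from injectivity on that space and the density of $\C_0^\infty(\Omega)$.
\end{proof}

\subsection{Comparison to earlier results}

For $\sigma>s$, Theorem~\ref{thm:main} is a global higher differentiability result with exactly matching exponents for data and solution. For $\sigma<s$, consistency of the inverses shows that a very weak solution whose data belong to $(\Wt^{s,p})^*$ has finite energy. Statements of these two types, which concern a single solution, go back to \cite{KMS,Schikorra}. What is new is \eqref{eq:stability}, and with it uniqueness below the energy space. In particular, every approximation of the data in the dual norm leads to the same solution.

The use of a solution-dependent weight and a small commutator to build a test function comes from \cite{IS,RW}. For the $p$-Laplacian, the corresponding bound on $u-v$ in \cite{GIS} carries an additive error, which is a power of $|q-p|$ times the size of the data. Theorem~\ref{thm:local counter} will show that such an error cannot be removed. Weighted estimates were used in \cite{BDSch} to prove uniqueness for a class of systems with quadratic growth, whose linearization is uniformly elliptic.

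\section{Non-uniqueness results}
\label{sec:nonunique}

We drop the assumption \eqref{eq:density}. We also allow $s=1$, in which case $\Lop := -\Delta_p$ and $A:=1$. The construction below covers the two cases
\begin{align*}
 \text{(I)} \quad p>2, \ \ 2/p<s \leq 1, \qquad\qquad \text{(II)} \quad 1<p<2, \ \ s=1.
\end{align*}
We let $Y := \bigcap_{0<\sigma<s}\Wt^{\sigma,p}$ if $s<1$, and $Y := \bigcap_{1<q<p}\W^{1,q}_0(\Omega)$ if $s=1$. Convergence in $Y$ means convergence in each of these spaces. For $\phi \in \C_0^\infty(\Omega)$, the map $u \mapsto \langle \Lop u,\phi \rangle$ is continuous on $Y$.

\subsection{From a Lavrentiev gap to two solutions}

For $s<1$ let $Du := \delta u/|x-y|^s$, and understand integrals with respect to $|x-y|^{-n} \, \d x \, \d y$. For $s=1$ let $Du := \nabla u$ and use Lebesgue measure. Put
\begin{align*}
 \mathcal{D}(u,u') := \int (|Du| + |Du'|)^{p-2} |Du-Du'|^2.
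\end{align*}
Given $v \in Y$, and with $\Phi(\xi) := |\xi|^p/p$, we define the \emph{relative energy}
\begin{align*}
 G(w) := \int A \big(\Phi(Dv+Dw) - \Phi(Dv) - \Phi'(Dv) \cdot Dw\big).
\end{align*}
The standard convexity inequalities for $\Phi$ give
\begin{align}
\label{eq:G}
 G(w) \approx \mathcal{D}(v+w,v) \approx \int (|Dv| + |Dw|)^{p-2}|Dw|^2.
\end{align}

\begin{lem}
\label{lem:gap}
Let $v,w_0 \in Y$. Suppose that $G(w_0)<\infty$ and that
\begin{align*}
 \inf_{\phi \in \C_0^\infty(\Omega)} G(w_0+\phi)>0.
\end{align*}
Then there exists $u \in Y$ with $u \neq v$ and $\Lop u = \Lop v$ in the sense of distributions on $\Omega$. In case (I), the difference $u-v$ belongs to the energy space, that is, to $\Wt^{s,p}$ if $s<1$ and to $\W^{1,p}_0(\Omega)$ if $s=1$.
\end{lem}

\begin{proof}
Let $w_k \in w_0 + \C_0^\infty(\Omega)$, $k \geq 1$, be a minimizing sequence and $u_k := v+w_k$. By uniform convexity,
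\begin{align*}
 \mathcal{D}(u_k,u_l) \lesssim G(w_k) + G(w_l) - 2G\big(\tfrac{w_k+w_l}{2}\big) \to 0 \qquad (k,l \to \infty).
\end{align*}
In case (I) we have $\int |Du-Du'|^p \leq \mathcal{D}(u,u')$, so $(w_k)$ converges in the energy space. In case (II), \eqref{eq:G} shows that $(u_k)$ is bounded in $\W_0^{1,q}(\Omega)$ for each $q<p$. H\"older's inequality gives
\begin{align*}
 \int |\nabla u_k - \nabla u_l|^q \leq \mathcal{D}(u_k,u_l)^{q/2} \bigg(\int_\Omega (|\nabla u_k| + |\nabla u_l|)^{\frac{q(2-p)}{2-q}}\bigg)^{1-q/2},
\end{align*}
where the inner exponent is at most $q$. So in both cases $u_k$ converges to some $u$ in $Y$.

If we had $u=v$, then Fatou's lemma would give $\mathcal{D}(u_k,v) \leq \limsup_l \mathcal{D}(u_k,u_l)$. This tends to $0$ as $k \to \infty$, contrary to $\inf_k G(w_k)>0$. Finally, for $\phi \in \C_0^\infty(\Omega)$ and $t \in \R$,
\begin{align*}
 0 \leq \lim_{k \to \infty} \big(G(w_k+t\phi) - G(w_k)\big) = \int_0^t \langle \Lop(u+t'\phi) - \Lop v, \phi \rangle \, \d t'.
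\end{align*}
Dividing by $t$ and letting $t \to 0$ from both sides yields $\langle \Lop u - \Lop v,\phi \rangle = 0$.
\end{proof}

That a Lavrentiev gap causes non-uniqueness for linear equations with a degenerate weight is due to Zhikov \cite{Zhikov}. The point here is that the weight can be produced by a function $v$ that misses the energy space by an arbitrarily small amount.

\subsection{The construction}
\label{subsec:construction}

The geometry is that of the fractal examples of Balci, Diening and Surnachev \cite{BDSu}, which in turn generalize Zhikov's checkerboard. After a translation and a dilation we may assume that $\Omega$ contains a ball as large as we please.

\emph{The Cantor set.} Let
\begin{align*}
 r_j := \theta^j (1+j/j_0)^{2/|sp-2|} \quad (j \geq 0), \qquad \theta := \begin{cases} 2^{-(p-1)/(sp-2)} & \text{in case (I)}, \\ 2^{-1/(2-p)} & \text{in case (II)}. \end{cases}
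\end{align*}
Since $\theta<1/2$, we can fix $j_0$ such that $\theta \leq r_{j+1}/r_j \leq \theta'$ for some $\theta'<1/2$ and all $j$. Let $\mathcal{C} \subset [0,1]$ be the symmetric Cantor set whose $j$-th generation consists of $2^j$ intervals of length $r_j$. Let $\mathfrak{m}$ be its natural probability measure, so that intervals of length $\lesssim r_j$ have measure $\lesssim 2^{-j}$. We write points as $x=(x_1,x_2,x'')$ and put
\begin{align*}
 \Sigma := \mathcal{C} \times \{0\} \times \R^{n-2}, \qquad r(x) := \dist(x,\Sigma).
\end{align*}
The \emph{level} $j(x)$ of $x \notin \Sigma$ is the largest $j \geq 0$ with $r(x) \leq r_j$, or $0$ if there is none. All functions entering the definition of $w_0$ and $v$ below are cut off to a fixed ball. Inside that ball, $r(x) \approx r_{j(x)}$, and the set $\{r \lesssim r_j\}$ has measure $\lesssim V_j := 2^j r_j^2$. We also put
\begin{align*}
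 (\alpha_j,\beta_j) := \begin{cases} (2^{-j},1) & \text{in case (I)}, \\ (1,2^{-j}) & \text{in case (II)}, \end{cases} \qquad E_j := V_j \alpha_j^p r_j^{-sp}.
\end{align*}
Both $\alpha_j/r_j$ and $\beta_j/r_j$ grow exponentially. By the choice of $r_j$,
\begin{align}
\label{eq:numerology}
 V_j\alpha_j\beta_j = r_j^2, \qquad E_j \approx \begin{cases} (1+j)^{-2} & \text{in case (I)}, \\ (1+j)^{2} & \text{in case (II)}. \end{cases}
\end{align}

\emph{The function $w_0$ and a vector field.} Let $\Xi$ be smooth, equal to $0$ on $(-\infty,-1]$ and equal to $1$ on $[1,\infty)$. Let $d := \dist(\cdot,\mathcal{C})$ and let $\tilde d$ be a regularized distance \cite[Ch.~VI]{Stein} with $d \lesssim \tilde d \leq d/2$ and $|\tilde d'| \lesssim 1$. The formulas
\begin{align*}
 f_1(x_1,x_2) := \int \Xi\Big(\frac{x_1-t}{|x_2|}\Big) \, \d\mathfrak{m}(t), \qquad f_2(x_1,x_2) := \Xi\Big(\frac{x_2}{\tilde d(x_1)}\Big)
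\end{align*}
define bounded functions that extend smoothly to $\R^2 \setminus (\mathcal{C} \times \{0\})$. We have $f_1(x_1,0) = \mathfrak{m}((-\infty,x_1])$, and at level $j$,
\begin{align}
\label{eq:f}
 |\nabla f_1| \lesssim \frac{2^{-j}}{r_j} \mathbf{1}_{\{|x_2| \geq d(x_1)\}}, \qquad |\nabla f_2| \lesssim \frac{1}{r_j}\mathbf{1}_{\{|x_2| \leq d(x_1)/2\}}.
\end{align}
Let $(g,g^*) := (f_1,f_2)$ in case (I) and $(g,g^*) := (f_2,f_1)$ in case (II). Take $\chi \in \C_0^\infty(\R^2)$ equal to $1$ near $[0,1] \times \{0\}$ and $\psi \in \C_0^\infty(\R^{n-2})$ with integral $1$, where $\psi=1$ if $n=2$. Take $\tilde\chi \in \C_0^\infty(\R^n)$ equal to $1$ near $\supp \chi \times \supp \psi$. With $\nabla^\perp := (-\partial_2,\partial_1)$, put
\begin{align*}
 w_0 := \tilde\chi g, \qquad X := \psi(x'') \big(\nabla^\perp(\chi g^*), 0\big).
\end{align*}
At level $j$ we have
\begin{align}
\label{eq:bounds}
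 |\nabla w_0| \lesssim \alpha_j/r_j, \qquad |X| \lesssim \beta_j/r_j.
\end{align}
We have $\sum_j V_j/r_j<\infty$, and almost every line parallel to a coordinate axis misses $\Sigma$. Hence $w_0$ and $\chi g^*$ are of class $\W^{1,1}$, and $X$ is integrable and divergence free. We claim that
\begin{align}
\label{eq:flux}
 \bigg|\int_{\R^n} X \cdot \nabla(w_0+\phi) \, \d x\bigg| = 1 \qquad (\phi \in \C_0^\infty(\R^n)).
\end{align}
The function $\phi$ does not contribute. By \eqref{eq:f}, what remains is $\int_{\R^2} g^* \, \nabla^\perp\chi \cdot \nabla g$. We have $f_2 = \mathbf{1}_{\{x_2>0\}}$ wherever $\nabla f_1 \neq 0$, so the divergence theorem gives
\begin{align*}
 \int_{\R^2} f_2 \, \nabla^\perp\chi \cdot \nabla f_1 = -\int_\R f_1(x_1,0) \, \partial_1\chi(x_1,0) \, \d x_1 = 1.
\end{align*}
Interchanging $f_1$ and $f_2$ only changes the sign, because $\int \nabla^\perp\chi \cdot \nabla(f_1f_2) = 0$. This proves \eqref{eq:flux}.

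\emph{The function $v$.} Let $\mathcal{T} := \supp X \setminus \Sigma$ in case (I) and $\mathcal{T} := \supp \nabla w_0 \setminus \Sigma$ in case (II). Let $\mathcal{T}^*$ be the union of the balls $B(x,\eps_1 r(x))$ with $x \in \mathcal{T}$, and let
\begin{align*}
 N_j := N_0 (1+j)^{4/|sp-2|}.
\end{align*}
Here $\eps_1$ is small and $N_0$ is large depending on $\eps_1$. We call \emph{cells} the maximal closed dyadic cubes $c \subset \R^n \setminus \Sigma$ whose side length satisfies $\ell(c) \leq r(x)/N_{j(x)}$ for all $x \in c$. They tile $\R^n \setminus \Sigma$, and $\ell(c) \approx r(x)/N_{j(x)}$ for $x \in c$. On each cell $c$ that meets $\mathcal{T}^*$ we put
\begin{align*}
 v := \alpha_{j} \, \frac{\dist(\cdot,\partial c)}{\ell(c)}, \qquad \text{where $j$ is the level of the center of $c$},
\end{align*}
and we put $v:=0$ elsewhere. Then $v$ is locally Lipschitz off $\Sigma$. Almost everywhere at level $j$,
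\begin{align}
\label{eq:v}
 |v| \lesssim \alpha_j, \qquad |\nabla v| \lesssim \frac{N_j\alpha_j}{r_j}, \qquad |\nabla v| \approx \frac{N_j\alpha_j}{r_j} \quad \text{on } \mathcal{T}^*.
\end{align}
By \eqref{eq:f}, the supports of $X$ and $\nabla w_0$ are separated near $\Sigma$ by a distance comparable to $r$. So we can fix $\eps_1$ and $N_0$ such that, for all $x \notin \Sigma$ with $r(x)$ sufficiently small,
\begin{align}
\label{eq:separation}
 \begin{cases}
 \text{$v$ or $w_0$ is constant on $B(x,\eps_1 r(x))$} & \text{in case (I)}, \\
 \text{$v=0$ near $x$ if $x \in \supp X$} & \text{in case (II)}.
 \end{cases}
\end{align}

\subsection{The non-local case}

\begin{thm}
\label{thm:nonlocal counter}
Let $p>2$ and $2/p<s<1$, let $\Omega$ be any non-empty bounded open set, and let $A$ be any kernel satisfying \eqref{eq:ellip}. There exist distinct $u,v \in \bigcap_{0<\sigma<s}\Wt^{\sigma,p}$ such that $\Lop u = \Lop v$ in $\Omega$. Their difference belongs to $\Wt^{s,p}$. In particular, $\Lop$ is not injective on any $\Wt^{\sigma,q}$ with $\sigma<s$ and $q \leq p$ near $(s,p)$.
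\end{thm}

\begin{proof}
We check the hypotheses of Lemma~\ref{lem:gap}. Call a pair $(x,y)$ \emph{near} if $|x-y|<\eps_1 r(x)$ and \emph{far} otherwise. Pairs with $|x-y| \geq 1$ are harmless, since $v$ and $w_0$ are bounded with compact support.

\emph{Step 1: Upper bounds.} Consider the far pairs with $|x-y| \approx r_j$ and at least one point in the support of $v$ or $w_0$. They have $r(x), r(y) \lesssim r_j$, so they form a set of measure $\lesssim V_jr_j^n$. On this set $|\delta v| + |\delta w_0| \lesssim \alpha_j$. This follows from \eqref{eq:v} and from
\begin{align*}
 |f_1(x_1,x_2) - \mathfrak{m}((-\infty,x_1])| \lesssim \mathfrak{m}([x_1-|x_2|,x_1+|x_2|]) \lesssim 2^{-j}.
\end{align*}
For near pairs we use the Lipschitz bounds \eqref{eq:bounds} and \eqref{eq:v}. Altogether, for $\sigma<s$,
\begin{align*}
 \semi{w_0}_{s,p}^p \lesssim \sum_j E_j < \infty, \qquad \semi{v}_{\sigma,p}^p \lesssim \sum_j N_j^p E_j r_j^{(s-\sigma)p} < \infty.
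\end{align*}
Thus $v,w_0 \in Y$. By \eqref{eq:G}, to see that $G(w_0)<\infty$ it remains to integrate $|\delta v|^{p-2}|\delta w_0|^2|x-y|^{-n-sp}$. The far pairs contribute $\lesssim \sum_j E_j$. By \eqref{eq:separation}, the near pairs contribute at finitely many levels only, and there both functions are Lipschitz.

\emph{Step 2: A Poincar\'e inequality with a small constant.} By a Whitney decomposition we cover $\mathcal{T}$ with open cubes $Q \subset \mathcal{T}^*$ of bounded overlap, such that $\ell(Q) \approx r$ on $Q$. We take $\chi_Q \in \C_0^\infty(Q)$ with $|\nabla\chi_Q| \lesssim 1/\ell(Q)$ and $\sum_Q \chi_Q = 1$ on $\mathcal{T}$. Let $w \in w_0 + \C_0^\infty(\Omega)$, denote its mean over $Q$ by $(w)_Q$, and put
\begin{align*}
 e := |\delta v|^{p-2}|\delta w|^2, \qquad G_Q := \iint_{Q \times Q} \frac{e}{|x-y|^{n+sp}} \, \d x \, \d y.
\end{align*}
Then $\sum_Q G_Q \lesssim G(w)$. We claim that if the center of $Q$ has level $j$, then
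\begin{align}
\label{eq:Poincare}
 \int_Q |w-(w)_Q|^2 \, \d x \lesssim N_j^{2-sp} \, r_j^{sp} \, \alpha_j^{2-p} \, G_Q.
\end{align}
Since $N_0$ is large, we can divide $Q$ into $N^n$ congruent subcubes of side $\ell \approx r_j/N_j$, each containing a cell, with $2 \leq N \approx N_j$. Let $U$ be the union of two subcubes with a common face. There is a constant $c_1>0$ such that $v \geq 2c_1\alpha_j$ on a fixed portion of $U$ and $v \leq c_1\alpha_j$ on another fixed portion. Therefore $\fint_U |\delta v(x,y)|^{p-2} \, \d y \gtrsim \alpha_j^{p-2}$ for every $x$. Lemma~\ref{lem:three point} uses only the triangle inequality, so it applies to $\varrho = |\delta v|^{p-2}$ whatever the value of $s$. Averaging it over $x,y,z \in U$ gives
\begin{align*}
 \alpha_j^{p-2} \int_U |w-(w)_U|^2 \, \d x \lesssim \ell^{-n} \iint_{U \times U} e \, \d x \, \d y \lesssim \ell^{sp} \iint_{U \times U} \frac{e}{|x-y|^{n+sp}} \, \d x \, \d y.
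\end{align*}
The discrete Poincar\'e inequality on $\{1,\dots,N\}^n$, applied to the means of $w$ over the subcubes, yields
\begin{align*}
 \int_Q |w-(w)_Q|^2 \, \d x \lesssim N^2 \sum_U \int_U |w-(w)_U|^2 \, \d x.
\end{align*}
Now \eqref{eq:Poincare} follows. \emph{Its constant improves with $N_j$ precisely because $sp>2$.}

\emph{Step 3: The gap.} The field $X$ is smooth and divergence free on each $Q$. So, by \eqref{eq:flux} and \eqref{eq:bounds}, with $j$ the level of the center of $Q$,
\begin{align*}
 1 \leq \sum_Q \bigg|\int_Q (w-(w)_Q) \, X \cdot \nabla\chi_Q \, \d x\bigg| \lesssim \sum_Q \beta_j r_j^{-2} |Q|^{1/2} \|w-(w)_Q\|_{\L^2(Q)}.
\end{align*}
We insert \eqref{eq:Poincare} and use the Cauchy--Schwarz inequality and \eqref{eq:numerology}. This gives
\begin{align*}
 1 \lesssim G(w) \sum_j V_j \beta_j^2 \alpha_j^{2-p} r_j^{sp-4} N_j^{2-sp} = G(w) \sum_j E_j^{-1}N_j^{2-sp} \lesssim G(w) \sum_j (1+j)^{-2}.
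\end{align*}
Hence $G$ is bounded away from zero on $w_0 + \C_0^\infty(\Omega)$, and Lemma~\ref{lem:gap} applies.
\end{proof}

\section{An application to the $p$-Laplacian}
\label{sec:local}

In the local setting the weight $|\nabla v|^{p-2}$ acts pointwise, and the construction works for every non-linear exponent.

\begin{thm}
\label{thm:local counter}
Let $p \in (1,\infty)$ with $p \neq 2$, and let $\Omega \subset \R^n$, $n \geq 2$, be any non-empty bounded open set. There exist distinct $u,v \in \bigcap_{1<q<p}\W^{1,q}_0(\Omega)$ such that
\begin{align*}
 \operatorname{div}(|\nabla u|^{p-2}\nabla u) = \operatorname{div}(|\nabla v|^{p-2}\nabla v)
\end{align*}
in the sense of distributions on $\Omega$. If $p>2$, then $u-v \in \W^{1,p}_0(\Omega)$.
\end{thm}

\begin{proof}
We use Section~\ref{subsec:construction} with $s=1$ and check the hypotheses of Lemma~\ref{lem:gap}. For $q<p$ we have
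\begin{align*}
 \int |\nabla v|^q + |\nabla w_0|^q \, \d x \lesssim \sum_j N_j^q E_j \Big(\frac{\alpha_j}{r_j}\Big)^{q-p} < \infty,
\end{align*}
because $\alpha_j/r_j$ grows exponentially, while $N_j$ and $E_j$ grow at most polynomially. So $v,w_0 \in Y$. Let $w$ range over $w_0 + \C_0^\infty(\Omega)$.

Suppose that $p>2$. Then $\int |\nabla w_0|^p \lesssim \sum_j E_j<\infty$, and $|\nabla v|^{p-2}|\nabla w_0|^2$ is bounded by \eqref{eq:separation}. Hence $G(w_0)<\infty$. By \eqref{eq:flux}, \eqref{eq:bounds}, \eqref{eq:v} and \eqref{eq:numerology},
\begin{align*}
 1 \leq \bigg(\int_{\mathcal{T}} |X|^2|\nabla v|^{2-p} \, \d x\bigg) \bigg(\int |\nabla v|^{p-2}|\nabla w|^2 \, \d x\bigg) \lesssim G(w) \sum_j E_j^{-1}N_j^{2-p},
\end{align*}
and the series converges.

Suppose that $p<2$. Then \eqref{eq:G} and \eqref{eq:v} give
\begin{align*}
 G(w_0) \lesssim \int_{\mathcal{T}} |\nabla v|^{p-2}|\nabla w_0|^2 \, \d x \lesssim \sum_j E_jN_j^{p-2} \lesssim \sum_j (1+j)^{-2} < \infty.
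\end{align*}
With $1/p+1/p'=1$ we have, by \eqref{eq:numerology},
\begin{align*}
 \int |X|^{p'} \, \d x \lesssim \sum_j V_j \Big(\frac{\beta_j}{r_j}\Big)^{p'} = \sum_j E_j^{-1/(p-1)} < \infty.
\end{align*}
So \eqref{eq:flux} bounds $\|\nabla w\|_{\L^p(\supp X)}$ from below, uniformly in $w$. On the other hand, $\nabla v$ is bounded on $\supp X$ by \eqref{eq:separation}. If $G(w)$ tended to $0$ along a sequence, then so would $\int_{\supp X} (1+|\nabla w|)^{p-2}|\nabla w|^2$. Since $\supp X$ has finite measure, $\|\nabla w\|_{\L^p(\supp X)}$ would tend to $0$ as well, a contradiction.

In both cases $G$ is bounded away from zero on $w_0 + \C_0^\infty(\Omega)$, and Lemma~\ref{lem:gap} concludes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABES}
P.~Auscher, S.~Bortz, M.~Egert, and O.~Saari.
\emph{Nonlocal self-improving properties: a functional analytic approach}.
Tunis. J. Math. \textbf{1} (2019), 151--183.

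\bibitem{BDSu}
A.~Kh. Balci, L.~Diening, and M.~Surnachev.
\emph{New examples on Lavrentiev gap using fractals}.
Calc. Var. Partial Differential Equations \textbf{59} (2020), Paper No.~180.

\bibitem{BR}
R.~F. Bass and H.~Ren.
\emph{Meyers inequality and strong stability for stable-like operators}.
J. Funct. Anal. \textbf{265} (2013), 28--48.

\bibitem{BDSch}
M.~Bul\'{\i}\v{c}ek, L.~Diening, and S.~Schwarzacher.
\emph{Existence, uniqueness and optimal regularity results for very weak solutions to nonlinear elliptic systems}.
Anal. PDE \textbf{9} (2016), 1115--1151.

\bibitem{BS}
M.~Bul\'{\i}\v{c}ek and S.~Schwarzacher.
\emph{Existence of very weak solutions to elliptic systems of $p$-Laplacian type}.
Calc. Var. Partial Differential Equations \textbf{55} (2016), Art.~52.

\bibitem{CT}
M.~Colombo and R.~Tione.
\emph{Non-classical solutions of the $p$-Laplace equation}.
J. Eur. Math. Soc.; arXiv:2201.07484.

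\bibitem{DPV}
E.~Di~Nezza, G.~Palatucci, and E.~Valdinoci.
\emph{Hitchhiker's guide to the fractional Sobolev spaces}.
Bull. Sci. Math. \textbf{136} (2012), 521--573.

\bibitem{GIS}
L.~Greco, T.~Iwaniec, and C.~Sbordone.
\emph{Inverting the $p$-harmonic operator}.
Manuscripta Math. \textbf{92} (1997), 249--258.

\bibitem{IS}
T.~Iwaniec and C.~Sbordone.
\emph{Weak minima of variational integrals}.
J. Reine Angew. Math. \textbf{454} (1994), 143--161.

\bibitem{KMS}
T.~Kuusi, G.~Mingione, and Y.~Sire.
\emph{Nonlocal self-improving properties}.
Anal. PDE \textbf{8} (2015), 57--114.

\bibitem{LS}
H.-S. Lee and K.~Song.
\emph{Self-improving properties for the fractional $p$-Laplacian via nonlinear commutators}.
arXiv:2606.26610.

\bibitem{Lewis}
J.~L. Lewis.
\emph{On very weak solutions of certain elliptic systems}.
Comm. Partial Differential Equations \textbf{18} (1993), 1515--1537.

\bibitem{MS}
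T.~Mengesha and A.~J. Salgado.
\emph{Self-improving properties for a class of elliptic and parabolic equations on bounded domains}.
arXiv:2606.06677.

\bibitem{RW}
R.~Rochberg and G.~Weiss.
\emph{Derivatives of analytic families of Banach spaces}.
Ann. of Math. (2) \textbf{118} (1983), 315--347.

\bibitem{Schikorra}
A.~Schikorra.
\emph{Nonlinear commutators for the fractional $p$-Laplacian and applications}.
Math. Ann. \textbf{366} (2016), 695--720.

\bibitem{Sneiberg}
I.~Ja. \v{S}ne\u{\i}berg.
\emph{Spectral properties of linear operators in interpolation families of Banach spaces}.
Mat. Issled. \textbf{9} (1974), 214--229.

\bibitem{Stein}
E.~M. Stein.
\emph{Singular Integrals and Differentiability Properties of Functions}.
Princeton University Press, 1970.

\bibitem{Widman}
K.-O. Widman.
\emph{H\"older continuity of solutions of elliptic systems}.
Manuscripta Math. \textbf{5} (1971), 299--308.

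\bibitem{Zhikov}
V.~V. Zhikov.
\emph{Weighted Sobolev spaces}.
Sb. Math. \textbf{189} (1998), 1139--1170.

\end{thebibliography}

\end{document}
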